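\documentclass[11pt]{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{algorithm2e}

\newcommand{\size}[1]{\mathrm{size}(#1)}
\newcommand{\Gal}[1]{\mathrm{Gal}(#1)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\disc}{\mathrm{disc}\,}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\AMco}{\mathrm{AM}\cap\mathrm{coAM}}

\title{A Quasipolynomial Time Algorithm for Galois Groups over Local Fields and Related Results}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We compute the Galois group of an irreducible polynomial $f$ of degree $n$ over a $p$-adic field, or over $\F_q((t))$, deterministically in time $n^{O(\log n)}$ times a polynomial in $p$ and $\size f$. The output is a set of generating permutations, and nothing is assumed about the ramification. Over $\Q$ we show that finding the exact order of $\Gal f$, for arbitrary $f$, is in $\AMco$. So it is not NP-hard unless the polynomial hierarchy collapses. This second result needs a uniform zero-free half-plane for Dedekind zeta functions, which follows from GRH and has recently been announced unconditionally.
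\end{abstract}

\section{Introduction}

The Galois group of a polynomial of degree $n$ can be exponentially large, yet it is generated by fewer than $n$ permutations of the roots. Can such generators, or even the order of the group, be found efficiently? This is one of the main questions in Lenstra's survey~\cite{Len}. Landau's algorithm~\cite{Lan} builds the splitting field, so its cost grows with the order of the group. The methods used in practice go back to Stauduhar~\cite{Sta,FK} and come with no subexponential bound.

Some properties of the group are known to be easy. Landau and Miller~\cite{LM} decide solvability in polynomial time. Arvind and Kurur~\cite{AK06} do the same for nilpotence and for the classes $\Gamma_d$. These tests inspect the small primitive groups along a chain of blocks. They do not determine how the actions on different blocks are tied together. Such ties can involve many roots at once, and the order of the group depends on them. Here we give two ways of finding them without building the splitting field.

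\subsection{The results of this article}

The main theorem computes the whole group when the base field is local.

\begin{theorem}\label{thm-local}
Let $K$ be a finite extension of $\Q_p$, or the field $\kappa((t))$ with $\kappa$ finite of characteristic $p$. Let $f\in K[X]$ be separable of degree $n$, and let $\varepsilon$ be the largest order of an element of $\Gal{f/K}$. Generators for $\Gal{f/K}\le S_n$ can be computed deterministically in time
\[
n^{O(\log n)}\cdot(p\cdot\varepsilon\cdot\size f)^{O(1)} .
\]
If $f$ is irreducible then $\varepsilon\le n^4$, so the time is $n^{O(\log n)}\cdot(p\cdot\size f)^{O(1)}$.
\end{theorem}

The difficult case is that of wild ramification, where $p\le n$. Every element of $S_n$ has order $\exp(O(\sqrt{n\log n}))$, so the time is subexponential in $n$ for reducible $f$ too. For $f\in\Q[X]$ the theorem computes the decomposition group at $p$.

Over $\Q$ we determine the order, in the weaker sense of an interactive proof. We use the following form of the Chebotarev theorem.

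\medskip\noindent
{\bf (C)}\ \ {\it There is an absolute constant $c$ with this property. Let $L/k$ be a Galois extension of number fields with group $G$, let $\mathcal C$ be a conjugacy class, and let $x\ge(2[L:\Q]+\log|\disc L|)^c$. Then the number of degree one primes of $k$ of norm at most $x$ that are unramified in $L$ with Frobenius in $\mathcal C$ is within $10\%$ of $(\#\mathcal C/\#G)\,x/\log x$.}
\medskip

Lagarias and Odlyzko~\cite{LO} proved this under the generalized Riemann hypothesis (GRH). It is enough that all Dedekind zeta functions be free of zeros in one fixed half-plane $\mathrm{Re}\,s>1-\delta$; see Frei, Sofos and Widmer~\cite{FSW}. Such a half-plane is the main result of a recent preprint of Cureton and Thorner~\cite{CT}. Granting their theorem, the next result is unconditional. Theorem~\ref{thm-local} does not use (C).

\begin{theorem}\label{thm-global}
Assume {\rm(C)}. For $f\in\Q[X]$ and a positive integer $m$ in binary, deciding whether $m$ divides $\#\Gal f$ is in $\mathrm{NP}\cap\mathrm{coAM}$, and deciding whether $\#\Gal f\ge m$ is in $\AMco$. Hence computing $\#\Gal f$ is not {\rm NP}-hard under Turing reductions unless the polynomial hierarchy collapses.
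\end{theorem}

We do not obtain an efficient algorithm over $\Q$. That problem remains open, as does polynomial time over local fields.

\subsection{\it Overview of the methods}

Theorem~\ref{thm-local} reduces to a $p$-group cover of the affine $x$-line in characteristic $p$. The reduction is an effective version of the close local fields of Krasner and Deligne~\cite{Del}, followed by the extension theorem of Harbater, Katz and Gabber~\cite{Har,Katz86}. As in Stauduhar's method, we keep a group $H$ that contains the Galois group and try to shrink it. We never evaluate a resolvent. Instead we add a second variable $s$ and build a cover of a surface whose fibre at $s=\infty$ is the given cover. The new cover is branched at a few values of $s$, and at each of them it is cyclic, governed by one generator of $H$. Every character of $H$ can then be read off at the branch points. The construction takes $O(\log n)$ rounds of linear algebra. The main work is to show that a round multiplies degrees by only a polynomial factor. Adding ramification at points where the cover built so far splits is an idea from the Scholz--Reichardt theorem~\cite[Chapter 2]{SerTop}.

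For Theorem~\ref{thm-global}, upper bounds on the order come from counting split primes, as in~\cite{AK03} and in Koiran's work~\cite{Koi}. The new part is a short certificate for lower bounds. It lists more Kummer classes than could exist if the group were smaller. They are found by the familiar method of killing a dual Selmer group with auxiliary primes.

\subsection{\it Presenting local fields and Galois groups}

A $p$-adic field $K$ is given by a monic $k\in\Z[T]$ that is irreducible over $\Q_p$. The input $f$ is monic with coefficients in $\Z[T]/(k)$. Over $\kappa((t))$ it is monic with coefficients in $\kappa[t]$. All polynomials are written densely, and $\size f$ includes the description of $K$. By scaling and Krasner's lemma, every separable extension can be given in this way. As usual the roots are numbered arbitrarily, so the output is defined up to conjugacy in $S_n$. Over $\Q$ we may assume that $f$ is monic, integral and squarefree.

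\subsubsection*{\it Previous complexity results}

Over $p$-adic fields, tame extensions have a direct description. Greve and Pauli~\cite{GP} treat Eisenstein polynomials whose ramification polygon has one side, and Greve~\cite{Gre} treats two sides. Doris~\cite{Dor} gave the first general method that avoids the splitting field, using resolvents. We know of no published subexponential bound for the general case. Over number fields the following are known.

\begin{theorem}[Landau \cite{Lan}]\label{thm-landau}
Whether the Galois group of a polynomial over a number field has at most $b$ elements can be decided in time polynomial in $b$ and the input size.
\end{theorem}

\begin{theorem}[Arvind--Kurur \cite{AK03}]
Under GRH, $\#\Gal f$ can be computed in $\mathrm{P}^{\#\mathrm{P}}$. A randomized polynomial time algorithm with an {\rm NP} oracle approximates it, and finds it exactly when $\Gal f$ is solvable.
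\end{theorem}

These bounds leave open whether the order is NP-hard to compute, even for $2$-groups.

\section{Preliminaries}

Let $\kappa$ be a finite field of characteristic $p$ and let $R=\kappa[x]$. For a scalar, vector or matrix $Y$, we write $Y^\phi$ for its entrywise $p$th power and $\wp Y=Y^\phi-Y$. Let $J$ denote the strictly upper triangular $d\times d$ matrices. Put $\UU=1+J$ and $\UU_w=1+J^w$.

Call $B$ \emph{admissible} if it is an integrally closed domain with $R\subseteq B\subseteq\widehat B=B_*[[x]]$ for some domain $B_*$, and $B\cap x\widehat B=xB$. Examples are $R$, $R[z,z^{-1}]$ and $R((z))$. Maps between admissible rings will always be induced by $\kappa$-algebra maps of the rings $B_*$. Note that $\wp$ is bijective on $x\widehat B$.

A \emph{system} over $B$ is a matrix $U\in\UU(xB)$, that is, a unitriangular matrix congruent to $1$ modulo $x$. The equation
\[
Y^\phi=UY
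\]
has a unique solution $Y_U\in\UU(x\widehat B)$. Its entries satisfy
\begin{equation}\label{eq-tower}
\wp Y_{ij}=U_{ij}+\sum_{i<k<j}U_{ik}Y_{kj},
\end{equation}
so they are integral and separable over $B$. In any field containing them, the unitriangular solutions are the $Y_Uh$ with $h\in\UU(\F_p)$. So the entries generate a Galois extension of the fraction field of $B$. The map $\sigma\mapsto Y_U^{-1}\sigma(Y_U)$ identifies its group with a subgroup $G_B(U)$ of $\UU(\F_p)$.

A \emph{polynomial on $\UU$} is a polynomial over $\F_p$ in the entries of a generic $Y\in\UU$. It is \emph{$H$-invariant} if it is unchanged by $Y\mapsto Yh$ for all $h\in H$. The lemmas of this section are standard in substance. We prove them in the form we need. In each, $H$ is a subgroup of $\UU(\F_p)$.

\begin{lemma}\label{lem-trace}
Let $w\ge1$ and let $T$ be a transversal of $H\cap\UU_w$ in $H$. There is a polynomial $\theta$ on $\UU$ of degree at most $pd^2$, depending only on $Y$ modulo $J^w$, with $\sum_{h\in T}\theta(Yh)=1$.
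\end{lemma}
\begin{proof}
Let $\theta_0=\prod_{0<j-i<w}(-Y_{ij}^{p-1})$. The $(i,j)$ entry of $Yu$ is $u_{ij}$ plus terms that involve only lower rows of $u$. Also $\sum_{a\in\F_p}(a+y)^{p-1}=-1$ identically in $y$. Summing over the first row of $u$, then the second, and so on, gives $\sum_u\theta_0(Yu)=1$, where $u$ runs over $\UU(\F_p)/\UU_w(\F_p)$. Take $\theta(Y)=\sum_u\theta_0(Yu)$ with $u$ running over representatives of the right cosets of $H\UU_w(\F_p)$.\qed
\end{proof}

\begin{lemma}\label{lem-basic}
Let $U$ be a system over $B$.
\begin{enumerate}
\item $G_B(U)\le H$ if and only if $F(Y_U)\in B$ for all $H$-invariant $F$. Hence applying a map $B\to B'$ to $U$ replaces $G_B(U)$ by a subgroup.
\item Suppose $G_B(U)\le H$. Each homomorphism $\chi:H\to\F_p$ has a class $[\chi,U]\in xB/\wp(xB)$, which is zero exactly when $\chi$ vanishes on $G_B(U)$. It is compatible with maps $B\to B'$.
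\item Replacing $U$ by $g^\phi Ug^{-1}$ with $g\in\UU(xB)$ changes neither $G_B(U)$ nor $[\chi,U]$.
\item Let $\nu$ be a real valuation on $B$ that is at least $-N$ on the entries of $U$, where $N\ge0$. If $F$ is a polynomial on $\UU$ and $F(Y_U)\in B$, then $\nu(F(Y_U))\ge-N\deg F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 holds because $B$ is integrally closed and the invariants of a finite group separate its orbits.

For part 2 take $\theta$ from Lemma~\ref{lem-trace} with $w=d$, and let $F(Y)=-\sum_h\chi(h)\theta(Yh)$. Then $F(Yh)=F(Y)+\chi(h)$. The element $\alpha=F(Y_U)-F(1)$ lies in $x\widehat B$, is integral over $B$, and satisfies $\sigma\alpha=\alpha+\chi(\sigma)$. These properties determine $\alpha$ modulo $xB$. Let $[\chi,U]$ be the class of $\wp\alpha$. It is zero if and only if $\alpha\in xB$, that is, if and only if $\chi$ vanishes on $G_B(U)$.

Part 3 holds because the new solution is $gY_U$. For part 4, extend $\nu$ to the field generated by $Y_U$. Induction on $j-i$ in (\ref{eq-tower}) gives $\nu(Y_{ij})\ge-N$.\qed
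\end{proof}

Let $\mathrm{AH}(T)=1+T+\cdots\in\F_p[[T]]$ be the Artin--Hasse series. Each $h\in\UU(\F_p)$ equals $\mathrm{AH}(\mathfrak n)$ for a nilpotent matrix $\mathfrak n=(h-1)+\cdots$ that is a polynomial in $h-1$. Define $C_h(y)=\mathrm{AH}(y\mathfrak n)$. If $h\in\UU_w$ then $C_h(y)\equiv1+y(h-1)$ modulo $J^{2w}$.

\begin{lemma}\label{lem-cyclic}
For $h\in H$ and $y\in xB$ we have $G_B(C_h(y))\le\langle h\rangle$, and $[\chi,C_h(y)]$ is the class of $\chi(h)y$.
\end{lemma}
\begin{proof}
We may assume $h\ne1$. The map $(a_0,a_1,\ldots)\mapsto\prod_i\mathrm{AH}(a_i\mathfrak n^{p^i})$ is a homomorphism from the additive group of Witt vectors to $\UU$. It commutes with $\phi$ and sends $1$ to $h$. Solve $a^\phi-a=(y,0,0,\ldots)$ with all $a_i\in x\widehat B$. The image of $a$ is then $Y_{C_h(y)}$. An automorphism adds some $k\in\Z_p$ to $a$. So it multiplies the solution by $h^k$ and adds $k$ to $a_0$. In the previous proof we may therefore take $\alpha=\chi(h)a_0$, and $\wp a_0=y$.\qed
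\end{proof}

Now fix distinct $P_0,\ldots,P_m\in\kappa$ and a new variable $s$. Put
\[
z_j=s-P_j,\qquad B=R[z_0^{-1},\ldots,z_m^{-1}],\qquad B_j=R((z_j)).
\]
From here on $B$ denotes this ring. It is admissible. It maps to $B_j$ by Laurent expansion, and to $R$ by evaluation at $s=\infty$. The polar part of $y\in B_j$ is written $y^-$; it lies in $B$. An element of $B$ without poles lies in $R$.

\begin{lemma}\label{lem-poles}\hfill
\begin{enumerate}
\item Let $a\in xB$ and $y_j\in xB_j$, with $y_0=0$. If $a\equiv y_j$ modulo $\wp(xB_j)$ for every $j$, then $a\equiv\sum_{j\ge1}(y_j^--y_j^-(P_0))$ modulo $\wp(xB)$.
\item For a system $U$ over $B$, the groups $G_{B_j}(U)$ generate $G_B(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a=y_j+\wp b_j$ and let $b=\sum_jb_j^-$. The element $a-\wp b-\sum_{j\ge1}(y_j^--y_j^-(P_0))$ has no poles. So it equals its value at $P_0$, which is $\wp((b_0-b)(P_0))$. This proves part 1.

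If part 2 failed, some nonzero homomorphism $\chi$ from the $p$-group $G_B(U)$ to $\F_p$ would vanish on every $G_{B_j}(U)$. Then $[\chi,U]$ would be zero over every $B_j$, and hence over $B$ by part 1. This contradicts Lemma~\ref{lem-basic}.\qed
\end{proof}

\section{Computing Galois groups over local fields}

\subsection{The algorithm for unitriangular systems}

The \emph{weight} of $h\ne1$ in $\UU(\F_p)$ is the largest $w$ with $h\in\UU_w$. A \emph{basis} of $H$ is a list $h_1,\ldots,h_m$ of nondecreasing weight whose members of weight $w$ give a basis of the vector space $(H\cap\UU_w)/(H\cap\UU_{w+1})$, for each $w$. Thus $m<d^2$. Sifting yields a basis and a power-commutator presentation on it in polynomial time~\cite{Luks92}. The homomorphisms $\chi:H\to\F_p$ are then the solutions $(\chi(h_j))_j$ of a known linear system. We set $h_0=1$ and attach $h_j$ to the point $P_j$.

The next theorem is the main step.

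\begin{theorem}[Proof in Appendix]\label{thm-model}
Let $E$ be a system over $R$ with entries of degree at most $D$, where $D\ge1$ and $\#\kappa\ge d^2$. Let a basis of a nontrivial group $H\ge G_R(E)$ be given. There are a system $U$ over $B$, matrices $g_j\in\UU(xB_j)$ and elements $y_j\in xR[z_j,z_j^{-1}]$, with $y_0=0$, such that
\[
U(\infty)=E\qquad\text{and}\qquad U=g_j^\phi\,C_{h_j}(y_j)\,g_j^{-1}\quad(0\le j\le m).
\]
The $y_j$ can be computed in time $(pd)^{O(\log d)}(D\log\#\kappa)^{O(1)}$.
\end{theorem}

\begin{algorithm}
\caption{The group of a unitriangular system}\label{alg}
\KwIn{A system $E$ over $R=\kappa[x]$, with $\#\kappa\ge d^2$}
\KwOut{A basis of $G_R(E)$}
$H:=\UU(\F_p)$\;
\While{$H\ne1$}{
Find a basis $h_1,\ldots,h_m$ of $H$, and compute $y_1,\ldots,y_m$ by Theorem~\ref{thm-model}\;
Look for a nonzero homomorphism $\chi:H\to\F_p$ with $\sum_j\chi(h_j)\,y_j^-(P_0)\in\wp(xR)$\;
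\lIf{there is none}{\Return $H$}
$H:=\ker\chi$\;
}
\Return $H$\;
\end{algorithm}

\begin{theorem}\label{thm-core}
Algorithm~\ref{alg} computes $G_R(E)$ in time $(pd)^{O(\log d)}(D\log\#\kappa)^{O(1)}$.
\end{theorem}
\begin{proof}
Suppose $G_R(E)\le H$ at the start of a round. By Lemmas~\ref{lem-basic} and~\ref{lem-cyclic}, $G_{B_j}(U)\le\langle h_j\rangle$. So $G_B(U)\le H$ by Lemma~\ref{lem-poles}. For any $\chi:H\to\F_p$, the class $[\chi,U]$ becomes $\chi(h_j)y_j$ over $B_j$. Apply Lemma~\ref{lem-poles} again and evaluate at $s=\infty$. This gives
\[
[\chi,E]=-\sum_j\chi(h_j)\,y_j^-(P_0)\quad\text{in }xR/\wp(xR).
\]
So the algorithm's test holds exactly when $\chi$ vanishes on $G_R(E)$. If it finds such a $\chi$, then $\ker\chi$ still contains $G_R(E)$. If it finds none, then $G_R(E)$ lies in no maximal subgroup of $H$, and so equals $H$.

Reducing a polynomial modulo $\wp(xR)$ to one with exponents prime to $p$ is $\F_p$-linear. Hence the search for $\chi$ is linear algebra. There are fewer than $d^2$ rounds.\qed
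\end{proof}

\subsection{Laurent series fields}

\begin{proposition}\label{prop-laurent}
The first assertion of Theorem~\ref{thm-local} holds for $K=\kappa((t))$.
\end{proposition}
\begin{proof}
\emph{Removing the tame part.} Consider the Galois extensions $K'=\kappa'((u))$ with $u^e=t$, where $p\nmid e$ and $\kappa'$ contains the $e$th roots of unity. The residue degree and the tame ramification index of the splitting field are orders of cyclic sections of $\Gal{f/K}$, so both are at most $\varepsilon$. Hence some $K'$ with $e\le\varepsilon$ and $[\kappa':\kappa]\le\varepsilon^2$ contains the maximal tame subextension. For this $K'$, the group $\Gal{f/K'}$ is a $p$-group. We try the fields $K'$ in order of degree until the next step succeeds.

\emph{Triangularizing Frobenius.} Let $M=K'[X]/(f)$ and $\Lambda=\kappa'[[u]][X]/(f)$, and let $\phi$ be the $p$th power map on $M$. The determinant of its matrix on $\Lambda$ has valuation $\delta=(p-1)v_u(\disc f)/2$. Under the equivalence between Frobenius modules and $\F_p$-representations~\cite[\S4.1]{Katz73}, $M$ corresponds to the permutation module on the roots. So if $\Gal{f/K'}$ is a $p$-group, every nonzero quotient of $M$ by a $\phi$-stable subspace has a nonzero $\phi$-fixed vector.

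If $a\in\Lambda\setminus u\Lambda$ then $\phi(a)\notin u^{\delta+1}\Lambda$. Hence all fixed vectors lie in $u^{-\delta}\Lambda$. Since $\phi-1$ is bijective on $u\Lambda$, they correspond to the kernel of the $\F_p$-linear map
\[
\phi-1:\ u^{-\delta}\Lambda/u\Lambda\longrightarrow u^{-p\delta}\Lambda/u\Lambda,
\]
and iterating $\phi$ gives them to any precision. Pick a nonzero one, divide $M$ by its span, replace $\Lambda$ by its image, and repeat. The valuation of the determinant does not increase, and each round loses $O(p\delta)$ digits of precision. In polynomial time we obtain a basis $b=(b_1,\ldots,b_n)^T$ of $M$ with $b^\phi=Wb$, where $W\in\UU(K')$ has poles of order at most $p\delta$. Here $d=n$.

Put $x=u^{-1}$ and $R=\kappa'[x]$. We solve $g^\phi W=Eg$ for $E\in\UU(R)$ and $g\in\UU(u\kappa'[[u]])$, one diagonal at a time. The equations are
\[
E_{ij}-\wp g_{ij}=W_{ij}+\sum_{i<k<j}(g_{ik}^pW_{kj}-E_{ik}g_{kj}).
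\]
Take for $E_{ij}$ the part of the right side that lies in $R$. By induction it has degree at most $p\delta$. The constant equation $Y^\phi=E(0)Y$ has a unitriangular solution over an extension of $\kappa'$ of degree at most $pn$, since this bounds the exponent of $\UU(\F_p)$. Enlarge $\kappa'$ to contain such a solution and at least $n^2$ elements. After the corresponding changes of basis we have $b^\phi=Eb$ with $E\in\UU(xR)$.

\emph{Recovering the permutations.} If $a\in K'$ and $\wp a\in R$, then $a\in R$. By induction on the entries, a matrix $S$ over $K'$ with $S^\phi E_1=E_2S$, for unitriangular $E_1,E_2$ over $R$, has entries in $R$. This applies to the matrices that express $1$, the products $b_ib_j$, and the conjugates of the $b_i$ under $\Delta=\Gal{K'/K}$ in the basis $b$. So $\mathcal A=\bigoplus_iRb_i$ is a $\Delta$-stable $R$-algebra.

Modulo $x$ we have $b_i^p=b_i$, so $\mathcal A/x\mathcal A\cong\kappa'^n$. By Hensel's lemma its $n$ points lift to a set $\Omega$ of $R$-algebra maps $\omega:\mathcal A\to\kappa'[[x]]$. The column $\omega(b)$ solves $y^\phi=Ey$. So $\omega(b)=Y_Eq_\omega$, where $q_\omega\in\F_p^n$ is its value at $x=0$. Hence $G_R(E)$ permutes $\Omega$ as it permutes the vectors $q_\omega$, and it does so faithfully. The group $\Delta$ acts on $\kappa'((x))$, and $\sigma\in\Delta$ acts on $\Omega$ by $\omega\mapsto\sigma\omega\sigma^{-1}$. The $q_\omega$ and this action are computed in $\mathcal A/x\mathcal A$. We get $G_R(E)$ from Theorem~\ref{thm-core} if $p\le n$; it is trivial if $p>n$. We output the group that $G_R(E)$ and $\Delta$ generate on $\Omega$.

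To see that this is correct, let $\mathcal A_1$ be the $\Delta$-invariants of $\mathcal A\otimes_R\kappa'(x)$. It is an \'etale $\kappa(t)$-algebra with completion $K[X]/(f)$ at $t=0$, and $\Omega$ is its set of geometric points. It splits over $\kappa'(x)(Y_E)$, whose group over $\kappa(t)$ is $G_R(E)\rtimes\Delta$. We must show that the decomposition group at $t=0$ is this whole group. It maps onto $\Delta$. If it did not contain $G_R(E)$, a nonzero class $[\chi,E]$ would have a representative in $\wp(K')\cap xR=\wp(xR)$, which is absurd.\qed
\end{proof}

\subsection{$p$-adic fields}

Valuations on local fields are normalized to have value group $\Z$. The next lemma is a weak form of Deligne's theorem~\cite{Del} that has a direct proof.

\begin{lemma}\label{lem-close}
Let $O$ and $O'$ be the rings of integers of two local fields, and suppose $O/\mathfrak m^k\cong O'/\mathfrak m'^k$. Let $g\in O[X]$ and $g'\in O'[X]$ be monic of degree $n$ and correspond under this isomorphism. If $k>4v(\disc g)$, their Galois groups are conjugate in $S_n$.
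\end{lemma}
\begin{proof}
Let $v_0=v(\disc g)=v(\disc g')$. Let $\mathcal S$ be the quotient of $O[X_1,\ldots,X_n]$ by the relations $\prod_i(X-X_i)=g(X)$. It is a free $O$-module. The group $S_n$ permutes the primitive idempotents of $\mathcal S\otimes\mathrm{Frac}(O)$ transitively, and the stabilizers are the conjugates of the Galois group. Over the splitting field the primitive idempotents are $\prod_{i<j}(X_i-\alpha_j)/(\alpha_i-\alpha_j)$, one for each ordering of the roots. So $\mathfrak m^{v_0}$ multiplies the integral closure of $\mathcal S$ into $\mathcal S$. The same holds for the algebra $\mathcal S'$ of $g'$.

Matching uniformizers identify $\mathfrak m^{-v_0}\mathcal S/\mathfrak m^{k-v_0}\mathcal S$ with its counterpart. An idempotent $\iota$ thus gives an element $a$ with $a^2-a\in\mathfrak m'^{k-2v_0}\mathcal S'$. In every field factor, $a$ is congruent to $0$ or $1$ modulo $\mathfrak m'^{k-2v_0}$. So $a$ is congruent to an idempotent $\iota'$ modulo $\mathfrak m'^{k-3v_0}\mathcal S'$. Distinct idempotents are not congruent modulo $\mathfrak m'\mathcal S'$. By symmetry, $\iota\mapsto\iota'$ is therefore an $S_n$-equivariant bijection. It preserves products because $k>4v_0$. So it preserves primitive idempotents.\qed
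\end{proof}

\begin{lemma}\label{lem-deep}
Given $f$ over a $p$-adic field $K$, we can find in time $(p\cdot\size f)^{O(1)}$ a finite extension $K'$ and a monic integral $g\in K'[X]$ such that $\Gal{g/K'}=\Gal{f/K}$ as permutation groups and $v(p)>4v(\disc g)$ in $K'$.
\end{lemma}
\begin{proof}
Let $r$ be the least prime above $\max(n,p)$ and let $\pi$ be a uniformizer of $K$. Put
\[
\pi_0=\pi^{1/r},\qquad\varpi=\pi_0(1+\pi_0),\qquad K_i=K(\pi_0,\varpi^{1/p^i}).
\]

\emph{The group does not change.} Let $L$ be the splitting field, $\zeta$ a primitive $r$th root of unity, and $L'=L(\zeta,\pi_0)$. Since $r\nmid n!$, we have $L\cap K_0=K$, and $\Gal{L'/K(\zeta)}=G'\times\langle\sigma\rangle$. Here $G'$ fixes $\pi_0$, and $\sigma$ has order $r$ and sends $\pi_0$ to $\zeta\pi_0$.

Suppose $\pm\varpi=a^p$ with $a\in L'$. The group $G'$ multiplies $a$ by $p$th roots of unity, and $\sigma$ fixes these because $r>p$. So $\sigma(a)/a\in K_0(\zeta)$. Hence $(1+\zeta\pi_0)/(1+\pi_0)$ is a $p$th power in $K_0(\zeta)$. This unit differs from $1$ by an element of valuation one, which is impossible for a $p$th power. Thus neither $\varpi$ nor $-\varpi$ is a $p$th power in $L'$, and $X^{p^i}-\varpi$ is irreducible over $L'$~\cite[VI, Theorem 9.1]{Lang}. It follows that $\Gal{f/K_i}=\Gal{f/K}$.

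\emph{The discriminant stays small.} Let $\mathcal G_i^u$ be the upper ramification groups of $K_i$, and let $\mathcal O_i$ be the maximal order of $K_i[X]/(f)$. The conductor--discriminant formula~\cite[Chapter VI]{SerLF} reads
\begin{equation}\label{eq-cond}
v(\disc\mathcal O_i)=\int_{-1}^\infty\bigl(n-\#\{\text{orbits of }\mathcal G_i^u\text{ on the roots}\}\bigr)\,du .
\end{equation}
Let $e_0$ be the valuation of $p$ in $K_0$. A field factor of $K_0[X]/(f)$ of degree $n'$ has discriminant of valuation at most $n'(1+e_0\log_pn)$~\cite[III, \S6]{SerLF}. As long as the normal subgroup $\mathcal G_0^u$ moves its $n'$ roots, it has at most $n'/2$ orbits on them. By the formula (\ref{eq-cond}) for each factor, $\mathcal G_0^{u_0}$ fixes all roots for $u_0=2e_0(1+\log_pn)$.

The different of $K_{i+1}/K_i$ has valuation $p^{i+1}e_0+p-1$, so its Herbrand function is $\max(u,pu-p^{i+1}e_0)$. That of $K_i/K_0$ is therefore $\psi_i(u)=\max_{0\le j\le i}p^j(u-je_0)$. We have $\mathcal G_i^{\psi_i(u)}\subseteq\mathcal G_0^u$~\cite[Appendix]{Del}, and $\psi_i(u_0)\le p^2n^2u_0$. So (\ref{eq-cond}) gives $v(\disc\mathcal O_i)\le n(1+p^2n^2u_0)$ for all $i$.

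\emph{Choosing $g$.} The algebra is defined over a number field, so we can compute $\mathcal O_i$ in polynomial time~\cite{BL}. By Nakayama's lemma we can pick a basis $\omega_1,\ldots,\omega_n$ of it over the integers of $K_i$. Let $\varpi_i=\varpi^{1/p^i}$ and consider the elements $\alpha_l=\sum_k\varpi_i^{lk}\omega_k$. For two distinct embeddings of the algebra, let $a_k$ be the difference of the images of $\omega_k$. Some $a_k$ has valuation at most $v(\disc\mathcal O_i)$. For all but fewer than $n$ values of $l$, the minimum of $v(a_k)+lk$ is attained only once. So for some $l\le n^3$, the characteristic polynomial $g$ of $\alpha_l$ satisfies
\[
v(\disc g)\le n^2(v(\disc\mathcal O_i)+n^4)\le(pn)^{O(1)}e_0 .
\]
In particular $\alpha_l$ generates the algebra. Since $v(p)=p^ie_0$ in $K_i$, we can take $K'=K_i$ with $p^i=(pn)^{O(1)}$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm-local}]
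For $p$-adic $K$, take $K'$ and $g$ from Lemma~\ref{lem-deep}. The ring of integers of $K'$ modulo $p$ is $\kappa[t]/(t^{v(p)})$, where $\kappa$ is the residue field. Lift the reduction of $g$ to a monic polynomial over $\kappa[t]$. By Lemma~\ref{lem-close} it has the same Galois group over $\kappa((t))$, and Proposition~\ref{prop-laurent} computes that group.

If $f$ is irreducible, its group is transitive and solvable. Take a maximal chain of blocks, with indices $n_i$ whose product is $n$. The group has a normal series whose $i$th factor embeds in a power of a primitive solvable group of degree $n_i$~\cite[Lemma 1]{AK06}. Such a primitive group has order at most $n_i^4$~\cite{Pal}. So the exponent of the Galois group is at most $n^4$.\qed
\end{proof}

\section{The order of a Galois group over $\Q$}

We assume (C) and write $\Gamma=\Gal{\overline\Q/\Q}$. For a finite $\Gamma$-set $X$, let $G_X$ be the permutation group that $\Gamma$ induces on it. \emph{Short} means of polynomial bit length.

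We present $X$ as the set of roots of a monic squarefree $f_X\in\Z[T]$. A $\Gamma$-invariant relation among at most three such sets is presented by the rational polynomial that interpolates its indicator function. This polynomial is short, and the verifier checks that it is idempotent.

A prime $\ell$ is \emph{good} if it divides none of the discriminants $\disc f_X$ in use. The \emph{picture at $\ell$} consists of the roots in $\overline\F_\ell$, the relations evaluated on them, and the Frobenius permutation. It is isomorphic to the true structure, equipped with a Frobenius element of $\Gamma$. A certificate can supply it: fix a tower of extensions of $\F_\ell$ for each small prime, and name the roots in tensor products of these fields. Any three roots then lie in a field of polynomial degree. So the verifier can check combinatorial properties of our sets in a single picture.

In a number field of degree $N$, each prime divides the discriminant at most $N(1+\log_2N)$ times. We use two consequences.
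\begin{itemize}
\item Every $\Gal f$-set of polynomial size has a short $f_X$, by Minkowski's theorem.
\item Let $L/\Q$ be Galois of at most exponential degree and unramified outside a short list of primes. By (C), each conjugacy class is the Frobenius class of a short prime outside any given short list.
\end{itemize}

\subsection{Certifying an abelian layer}

Let $Y$ be a $\Gamma$-set with a fixed point free permutation $\tau$ of prime order $p$ that commutes with $\Gamma$. Let $Z=Y/\langle\tau\rangle$ and $A=\F_p^Z$. An element $\gamma\in\Gamma$ that fixes $Z$ pointwise acts on each fibre as a power of $\tau$. The exponents form a vector $a(\gamma)\in A$. These vectors make up a submodule $V\cong\ker(G_Y\to G_Z)$ of $A$.

A single Frobenius element exhibits one vector of $V$. But vectors seen at different primes have unrelated labellings, so their independence cannot be checked directly. The next theorem gets around this.

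\begin{theorem}\label{thm-layer}
Given $Y$, $\tau$ and the map $Y\to Z$, the statement $\dim V\ge d$ has a short certificate that can be checked in polynomial time.
\end{theorem}
\begin{proof}
Let $N=\#Z$ and $K=\Q[T]/(f_Z)$. Let $S$ consist of $\infty$ and the primes dividing $p\,\disc f_Y\,\disc f_Z$. Let $\Gamma_S$ be the largest quotient of $\Gamma$ unramified outside $S$. Write $M(1)=M\otimes\mu_p$ and $h^i(M)=\dim H^i(\Gamma_S,M)$. Kummer theory gives $H^1(\Gamma,A(1))=K^\times/K^{\times p}$.

\emph{A bound that does not depend on $V$.} The $S$-unit theorem and Minkowski's bound on the class number give $h^1(A(1))\le h$, where $h=N\lceil\#S+\log_2|\disc f_Z|\rceil$. Tate's Euler characteristic formula~\cite[I, Theorem 5.1]{Mil} implies $h^2(M)\le h^1(M)$ for every finite $\F_p[\Gamma_S]$-module $M$. The long exact sequence for $V\subseteq A$ now gives
\begin{equation}\label{eq-r}
h^2(V(1))\le h^1(V(1))\le h+N,\qquad h^1((A/V)(1))\le r:=2h+N .
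\end{equation}

\emph{The certificate.} Call a prime $q\notin S$ \emph{split} if $f_Z$ splits modulo $q$. Its Frobenius $\varphi_q$ gives a vector $a_q=a(\varphi_q)\in V$. An element $b\in K^\times$ gives a vector in $(\Q_q^\times)^Z$, and we let $\mathrm{val}_q(b)\in A$ be its valuation modulo $p$. If $q\equiv1\pmod p$ and $\mathrm{val}_q(b)=0$, let $\mathrm{res}_q(b)\in A$ be the vector of $p$th power residue symbols of the unit parts. All three vectors are indexed by the roots of $f_Z$ modulo $q$.

The certificate consists of distinct split primes $\ell_0,\ldots,\ell_r\equiv1\pmod p$ and algebraic integers $b_{ij}\in K^\times$, for $0\le i\le r$ and $1\le j\le d$. They must satisfy the following.
\begin{enumerate}
\item[(a)] For every prime $q\notin S$ and every $b_{ij}$, either the valuations of $b_{ij}$ above $q$ are all divisible by $p$, or $q$ is split and $\mathrm{val}_q(b_{ij})\in\F_pa_q$.
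\item[(b)] $\mathrm{val}_{\ell_k}(b_{ij})=0$ for all $k$, and $\mathrm{res}_{\ell_k}(b_{ij})=0$ for $k\ne i$.
\item[(c)] For each $i$, the $d$ vectors $\mathrm{res}_{\ell_i}(b_{ij})$ are linearly independent.
\end{enumerate}
The certificate includes the factorizations of the norms of the $b_{ij}$, and the pictures at the $\ell_k$ and at the prime factors outside $S$. The conditions can then be checked by Hensel lifting. None of them compares labellings at two different primes.

\emph{Soundness.} By (a), the image of each $b_{ij}$ in $H^1(\Gamma,(A/V)(1))$ is unramified outside $S$. Suppose $\dim V<d$. By (b) and (c), for each $i$ one of these images is nonzero at $\ell_i$ and zero at every other $\ell_k$. This gives $r+1$ independent classes, contradicting (\ref{eq-r}).

\emph{Completeness.} Let $\dim V\ge d$, and choose a set $\Lambda=\{\ell_0,\ldots,\ell_r\}$ of short primes as above. Let $V^*=\mathrm{Hom}(V,\F_p)$. Let $\Psi$ be the space of classes in $H^1(\Gamma_{S\cup\Lambda},V^*)$ that are locally trivial on $S$. By Poitou--Tate duality~\cite[I, Theorem 4.10]{Mil}, the subspace unramified on $\Lambda$ is dual to a subspace of $H^2(\Gamma_S,V(1))$. So $\dim\Psi\le r+(r+1)N$.

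Suppose $\psi\in\Psi$ is ramified on $\Lambda$. Then some inertia element $\iota$ has $\psi(\iota)\ne0$ and $a(\iota)=0$. On the kernel of $\Gamma\to G_Z$, both $\psi$ and $a$ are equivariant homomorphisms, and $a$ maps onto $V$. Choose $\gamma$ in this kernel with $\langle\psi(\iota),a(\gamma)\rangle\ne0$. The conjugation invariant function $\langle\psi,a\rangle$ takes different values at $\gamma$ and $\gamma\iota$, so one of the values is nonzero. The field cut out by $Y$ and $\psi$ has at most exponential degree and is unramified outside $S\cup\Lambda$. Hence there is a short split prime $q\notin\Lambda$ with $\langle\psi(\varphi_q),a_q\rangle\ne0$.

Choosing such primes greedily gives a set $Q$ of at most $\dim\Psi$ primes with this property: if $\psi\in\Psi$ and $\langle\psi(\varphi_q),a_q\rangle=0$ for all $q\in Q$, then $\psi$ is unramified on $\Lambda$.

Let $S'=S\cup\Lambda\cup Q$. We want a class in $H^1(\Gamma_{S'},V(1))$ with prescribed unramified localizations on $\Lambda$, with valuation in $\F_pa_q$ at each $q\in Q$, and with no condition on $S$. Poitou--Tate duality says that the images of $H^1(\Gamma_{S'},V(1))$ and $H^1(\Gamma_{S'},V^*)$ in the sums of local groups over $S'$ are exact annihilators. So it suffices that the prescribed localizations be orthogonal to every $\psi$ that is trivial on $S$, and unramified with $\langle\psi(\varphi_q),a_q\rangle=0$ on $Q$. Such a $\psi$ is unramified on $\Lambda$, and unramified classes are orthogonal. So the class exists. Prescribing $d$ independent vectors of $V$ at $\ell_i$, one at a time, and zero at the other $\ell_k$, we obtain the $b_{ij}$ modulo $p$th powers.

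It remains to make them short. In each field factor $K_1$ of $K$ write $(b)=\mathfrak c\,\mathfrak a^p$, where $\mathfrak c$ is integral and supported above $S'$, with exponents less than $p$. Minkowski's theorem gives a nonzero $y\in\mathfrak a^{-1}$ such that all conjugates of the algebraic integer $by^p$ are at most $|\disc K_1|^{p/2}\,\mathrm{Norm}(\mathfrak c)$ in absolute value.\qed
\end{proof}

\subsection{The protocol}

Let $T$ be a nonabelian finite simple group and let $\mu(T)$ be its least faithful permutation degree. We use three facts; the first and third depend on the classification.
\begin{enumerate}
\item $\#\Out(T)\le\mu(T)$~\cite{AG}.
\item If a direct product of such groups $T_i$ embeds in $S_n$, then $\sum_i\mu(T_i)\le n$~\cite{EP}.
\item Some nonidentity element of $T$ has at most $\mu(T)^{O(1)}$ images under $\mathrm{Aut}(T)$.
\end{enumerate}
For the third fact, use the degrees in~\cite[Chapter 5]{KL}. In an alternating group take a $3$-cycle. In a classical group of dimension $k>8$ over $\F_q$, take the image of a unipotent $u\neq1$ with $\mathrm{rank}(u-1)\le2$. Automorphisms permute these elements, there are $q^{O(k)}$ of them, and $\mu(T)\ge q^{\Omega(k)}$. In all other cases $\#T\le\mu(T)^{O(1)}$.

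\begin{theorem}\label{thm-np}
Deciding whether $m$ divides $\#\Gal f$ is in {\rm NP}.
\end{theorem}
\begin{proof}
The certificate is a chain of $\Gamma$-sets with at most $n$ points each, starting with the roots of $f$. Each step $X\to X'$ carries an integer $k$ and a proof that $k\cdot\#G_{X'}$ divides $\#G_X$. The verifier checks that $m$ divides the product of the integers $k$. We describe two kinds of step. We show that whenever $G_X\ne1$ there is a step with $k>1$ and $k\cdot\#G_{X'}=\#G_X$. So at most $\log_2n!$ steps account for the whole order.

\emph{Abelian step.} The prover gives $Y$, $\tau$ and $X'=Z$ as above, with a certificate for $\dim V\ge d$, and $k=p^d$. The prover also gives invariant relations between $Y$ and $X$ such that no two points of $Y$ have the same neighbours in all of them. This shows that $G_Y$ is a quotient of $G_X$, so the step is sound.

Suppose $G_X$ has a nontrivial elementary abelian normal $p$-subgroup. Its orbits $O$ are affine spaces over $\F_p$. Let $Y$ be the set of pairs $(O,u)$ with $u:O\to\F_p$ affine, and let $\tau$ add $1$ to $u$. Use the $p$ relations ``$\alpha\in O$ and $u(\alpha)=c$''. Then $G_Y\cong G_X$, $\#Z=\#X$ and $V\ne0$. Take $d=\dim V$.

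\emph{Semisimple step.} The prover gives $\Gamma$-sets $C$, $I$, $X'$ with invariant maps $C\to I$ and $X'\to I$. The prover also gives an invariant relation on $C\times X\times X$ that makes each member of $C$ a permutation of $X$. Let $T_i$ be the group generated by the fibre $C_i$ over $i\in I$. The verifier makes four checks, using standard permutation group algorithms~\cite{Luks93}.
\begin{enumerate}
\item The $T_i$ are distinct, commute with each other, and are nonabelian simple. The order of their product $\Sigma$ is $k$.
\item For each $\Gamma$-orbit in $C$, the Frobenius of some supplied good prime acts on $X$ as a member of that orbit.
\item Each stabilizer $\Gamma_i$ induces a group of order at most $n$ on the fibre $X'_i$. This is checked by Theorem~\ref{thm-landau}.
\item For every good prime up to a fixed polynomial in the size of the sets' polynomials: if Frobenius fixes $i$ and induces an inner automorphism of $T_i$, then it fixes $X'_i$ pointwise.
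\end{enumerate}
Checks 1 and 2 show that $\Sigma$ is a normal subgroup of $G_X$. They also show that $T_i$ permutes the members of $C_i$ by conjugation. So being inner, in check 4, is a membership test in that action.

We claim that the kernel of $\Gamma_i\to\Out(T_i)$ fixes $X'_i$ pointwise. The image of $\Gamma_i$ in $\Out(T_i)\times\mathrm{Sym}(X'_i)$ has order at most $n^2$, and the corresponding extension of $\Q(i)$ is unramified at good primes. By (C), each class in this image is the Frobenius class of a degree one prime above a polynomially bounded good prime. Check 4 therefore proves the claim. Hence the preimage of $\Sigma$ in $\Gamma$ fixes $X'$ pointwise, and the step is sound.

Suppose $G_X\ne1$ has no nontrivial abelian normal subgroup. Let $\Sigma=\prod_{i\in I}T_i$ be its socle, which has trivial centralizer. For one $i$ in each orbit on $I$, put in $C$ the conjugacy class of an element of $T_i$ given by fact 3. For the same $i$, put in $X'$ the coset space of the product of $T_i$ and its centralizer. Then $\#C\le n^{O(1)}$, and $\#X'\le\sum_i\#\Out(T_i)\le n$. The kernel of $G_X$ on $X'$ is exactly $\Sigma$, and all four checks pass.\qed
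\end{proof}

\begin{proof}[of Theorem~\ref{thm-global}]
Merlin sends $m_0\le n!$ with a certificate that $m_0$ divides $\#\Gal f$. So the order is either $m_0$ or at least $2m_0$. Consider the good primes up to $x$ modulo which $f$ splits. Membership in this set is decidable in polynomial time. For a suitable short $x$, (C) shows that it has at least $0.8\,x/(m_0\log x)$ elements in the first case, and at most $0.6\,x/(m_0\log x)$ in the second. The Goldwasser--Sipser protocol~\cite{GS} proves lower bounds on the size of such a set, given a constant factor gap. With it Merlin proves that the first case holds.

Arthur now knows the exact order, and can answer either question or its negation. Finally, $\AMco$ is closed under polynomial time Turing reductions, and $\mathrm{NP}\subseteq\mathrm{coAM}$ collapses the polynomial hierarchy~\cite{BHZ}.\qed
\end{proof}

Comparing the orders for $f$, $g$ and $fg$ gives the following.

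\begin{corollary}
Assume {\rm(C)}. Equality, inclusion and linear disjointness of the splitting fields of $f,g\in\Q[X]$ can be decided in $\AMco$.
\end{corollary}

\appendix
\section{Appendix: Proof of Theorem~\ref{thm-model}}

The letter $c$ denotes a quantity bounded by $(pd)^{O(1)}$, not always the same one.

For an integer $\lambda\ge1$ and a series $a=\sum_ka_k(x)z^k\in R((z))$, put
\[
\nu_\lambda(a)=\inf_{a_k\neq0}\ (k-\deg(a_k)/\lambda).
\]
The series with $\nu_\lambda>-\infty$ form a ring. On it $\nu_\lambda$ is a valuation, because the terms that attain the infimum form a monomial times a power series in $x^\lambda z$. Also $\nu_\lambda(a)\le\mathrm{ord}_z(a)$, and $\nu_\lambda(a)$ is nondecreasing in $\lambda$.

Call $a$ \emph{$N$-bounded} if $\nu_\lambda(a)\ge-N$. An element of $B$ is $N$-bounded if all its expansions are, and a matrix is if its entries are. An $N$-bounded element of $B$ has poles of order at most $N$ and $x$-degree at most $\lambda N$, as one sees from its polar parts and its constant term at $P_0$. Conversely, these two bounds make an element of $B$ or of $R[z,z^{-1}]$ $2N$-bounded.

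We work in stages $w=1,2,4,\ldots$. The data at stage $w$ are $U$, $g_j$ and $y_j$ in the rings named in the theorem, with $U(\infty)=E$ and
\begin{equation}\label{eq-stage}
U\equiv U_j:=g_j^\phi\,C_{h_j}(y_j)\,g_j^{-1}\pmod{J^w}\qquad(0\le j\le m).
\end{equation}
We also require $y_j=0$ if $j=0$ or if $h_j$ has weight at least $w$. At stage $1$ take $U=E$, $g_j=1$ and $y_j=0$. These are $1$-bounded for $\lambda=D$. We are done when $w\ge d$.

\begin{lemma}\label{lem-step}
From stage $w$ data that are $N$-bounded for $\lambda$, we obtain stage $2w$ data that are $cN$-bounded for $c\lambda$. This takes one linear system over $\F_p$ of size $(pdN\lambda\log\#\kappa)^{O(1)}$, followed by a convergent iteration.
\end{lemma}
\begin{proof}
Let $A=J^w/J^{2w}$. The group $\UU$ acts on $A$ by conjugation, written $\Ad$, and $\UU_w$ acts trivially. Let $I$ be the set of $j$ for which $h_j$ has weight in $[w,2w)$. For $j\in I$ let $v_j\in A$ be the class of $h_j-1$. The $v_j$ are a basis of the image $V$ of $H\cap\UU_w$ in $A$, and $V$ is stable under $H$. We extend scalars in $A$ and $V$ without changing notation.

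\medskip\noindent\emph{Step 1: the equation.} Define $\delta_j\in A\otimes xB_j$ by $U\equiv(1+\delta_j)U_j$ modulo $J^{2w}$. We will replace $U$ by $(1+\xi)U$ and $g_j$ by $(1+\gamma_j)g_j$, with $\xi\in A\otimes xB$ and $\gamma_j\in A\otimes xB_j$ lifted entrywise to $J^w$. We will also choose $y_j$ for $j\in I$. Put
\[
L\gamma=\gamma^\phi-\Ad(U)\gamma,\qquad u_j=\Ad(g_j^\phi)v_j\ \ (j\in I),\qquad u_j=0\ \ (j\notin I).
\]
Multiplying out modulo $J^{2w}$, the conditions for stage $2w$ become
\begin{equation}\label{eq-linear}
\xi(\infty)=0,\qquad\delta_j+\xi-L\gamma_j-y_ju_j=0\quad(0\le j\le m).
\end{equation}
These equations are linear over $\F_p$. Steps 2 and 3 prove that they have an approximate solution of small degree. The algorithm does not carry out those two steps.

\medskip\noindent\emph{Step 2: a solution modulo $V$.} We first define some polynomial maps of degree at most $c$ in a generic $Y\in\UU$. Let $Y^\flat$ be $Y$ with the entries at distance $w$ or more from the diagonal set to zero. Let $F_0(Y)\in A$ be the class of $(Y^\flat)^{-1}Y-1$. With $\theta$ and $T$ from Lemma~\ref{lem-trace}, put
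\[
\Psi(Y)=\sum_{h\in T}\theta(Yh)\,\Ad(Yh)F_0(Yh).
\]
For $a\in J^w$ we have $F_0(Y(1+a))=F_0(Y)+a$. In particular, changing the transversal $T$ changes $\Psi(Y)$ by an element of $\Ad(Y)V$. It follows that
\begin{align}
\Psi(Y(1+a))&=\Psi(Y)+\Ad(Y)a&&(a\in J^w),\label{eq-psi1}\\
\Psi(Yh)&\equiv\Psi(Y)\pmod{\Ad(Y)V}&&(h\in H).\label{eq-psi2}
\end{align}

Fix a projection $\pr:A\to V$ over $\F_p$ that respects the filtration by powers of $J$. Then $\pr\circ\Ad(Y)$ is unipotent on $V$. So $\pr$ maps $\Ad(Y)V$ isomorphically onto $V$, and the inverse $\beta(Y)$ is polynomial in $Y$. The map $\Pi(Y)=1-\beta(Y)\pr$ kills $\Ad(Y)V$ and is the identity modulo $\Ad(Y)V$. Both $\beta$ and $\Pi$ depend only on $\Ad(Y)V$, so they are invariant under $H^+=H\UU_w(\F_p)$.

Let $L_Y\gamma=\gamma^\phi-\Ad(Y^\phi Y^{-1})\gamma$. Then
\begin{equation}\label{eq-L}
L_Y(\Ad(Y)a)=\Ad(Y^\phi)\,\wp a .
\end{equation}
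So $L_Y$ sends $\Ad(Y)V$ into $\Ad(Y^\phi)V$, and it kills $\Ad(Y)a$ when $a$ is defined over $\F_p$. Define
\[
\Theta(Y)=\Pi(Y)\Psi(Y),\qquad\Xi(Y)=\Pi(Y^\phi)L_Y\Psi(Y).
\]
By (\ref{eq-psi1}) and (\ref{eq-psi2}), $\Theta$ is $H$-invariant and $\Xi$ is $H^+$-invariant.

Now put $Y=Y_U$ and $Y_j=Y_{U_j}=g_jY_{C_j}$, where $C_j=C_{h_j}(y_j)$. By (\ref{eq-stage}) and uniqueness of solutions, $Y=Y_j(1+e_j)$ with $e_j\in J^w$. Lemma~\ref{lem-cyclic} then gives $G_{B_j}(U)\le H^+$, and Lemma~\ref{lem-poles} gives $G_B(U)\le H^+$. By Lemma~\ref{lem-basic}, $\Xi(Y)$ and $\beta(Y^\phi)$ have entries in $B$ and are $cN$-bounded. Since $G_R(E)\le H$, likewise $\Theta(Y_E)$ has entries in $R$ and is $cN$-bounded.

Next, expand $\Theta(g_jY_{C_j})$ in monomials in the entries of $g_j$. The coefficients are $H$-invariant polynomials of degree at most $c$, evaluated at $Y_{C_j}$. Apply Lemmas~\ref{lem-basic} and~\ref{lem-cyclic} over $R[z_j,z_j^{-1}]$. They show that $\Theta(Y_j)$ has entries in $B_j$ and is $cN$-bounded. Set
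\[
\xi^0=L\Theta(Y_E)-\Xi(Y),\qquad\gamma_j^0=\Theta(Y_E)-\Theta(Y_j),\qquad r_j=\delta_j+\xi^0-L\gamma_j^0 .
\]
Modulo $x$, the matrices $Y$, $Y_j$ and $Y_E$ become $1$ and $L$ becomes $\wp$. So $\xi^0$, $\gamma_j^0$ and $r_j$ are divisible by $x$.

Write $\mathcal W=\Ad(Y^\phi)V$. From $U=Y^\phi Y^{-1}$ we get $\delta_j=\Ad(Y^\phi)\wp e_j$. By (\ref{eq-psi1}) and (\ref{eq-L}),
\[
\delta_j=L\Psi(Y)-L\Psi(Y_j)\equiv\Xi(Y)-L\Theta(Y_j)\pmod{\mathcal W}.
\]
Hence $r_j\in\mathcal W$. At $s=\infty$ the matrix $Y$ becomes $Y_E$, so $\xi^0(\infty)\in\Ad(Y_E^\phi)V$. For $j\in I$ we have $Y_j=g_j$, so $u_j\in\mathcal W$ as well.

Fix $N_0=cN$ such that $\delta_j$, $\xi^0$, $\gamma_j^0$, $r_j$, $u_j$, $\beta(Y^\phi)$ and $\Ad(U)^{\pm1}$ are all $N_0$-bounded. Put $M=12N_0$.

\medskip\noindent\emph{Step 3: using the new branch points.} Write $r_{jk}$ and $u_{jk}$ for the $v_k$-coordinates of $\pr(r_j)$ and $\pr(u_j)$. Conjugation changes $v_j$ only by terms of larger weight. So for $j\in I$ we have $u_{jj}=1$, and $u_{jk}=0$ for $k<j$.

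Take the indices $k\in I$ in increasing order. Choose $\eta_k\in xB$ so that $-\eta_k(\infty)$ is the $v_k$-coordinate of $\pr(\xi^0(\infty))$, and
\[
\eta_k\equiv-r_{jk}+y_ju_{jk}\pmod{z_j^M}\qquad\text{for all }j\ne k .
\]
The right side involves only those new $y_j$ that are already chosen. We may take $\eta_k$ to be the sum of the prescribed polar parts and a polynomial of degree at most $mM$ in $z_k^{-1}$, found by Hermite interpolation. Then let $y_k$ be the expansion of $\eta_k+r_{kk}$ at $P_k$, truncated modulo $z_k^M$.

Each $y_k$ has a pole of order at most $mM$. So the coefficients of $u_j$ that enter the congruences have index less than $(m+1)M$, and $x$-degree at most $\lambda(m+2)M$. Interpolation is $\kappa$-linear. Hence each index $k$ raises the largest $x$-degree by at most $\lambda(m+2)M$. All $\eta_k$ and $y_k$ are therefore $cM$-bounded.

Put $\xi=\xi^0+\beta(Y^\phi)\sum_k\eta_kv_k$. Then $\xi(\infty)=0$. The vector
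\[
\delta_j+\xi-L\gamma_j^0-y_ju_j
\]
lies in $\mathcal W$, and its image under $\pr$ is divisible by $z_j^M$. It is recovered from that image by $\beta(Y^\phi)$, so it is divisible by $z_j^{M-N_0}$. This remains true when $\gamma_j^0$ is truncated modulo $z_j^M$.

We have shown that, for a suitable $N_1=cM$, the following problem has a solution.
\begin{quote}
Find $\xi$, the $\gamma_j$, and the $y_j$ for $j\in I$, all divisible by $x$, with poles of order at most $N_1$ and $x$-degree at most $\lambda N_1$. The $\gamma_j$ and $y_j$ must be Laurent polynomials of degree less than $M$ in $z_j$. We require $\xi(\infty)=0$, and that the $j$th equation of (\ref{eq-linear}) hold modulo $z_j^{M/2}$.
\end{quote}
This is a linear system of the stated size. The algorithm takes any solution of it.

\medskip\noindent\emph{Step 4: an exact solution.} Let $\rho_j$ be the left side of the $j$th equation of (\ref{eq-linear}) for that solution. It is divisible by $xz_j^{M/2}$, and it is $c_1M$-bounded for some integer $c_1\le(pd)^{O(1)}$. Put $\lambda'=(4c_1+2)\lambda$. Then
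\[
\nu_{\lambda'}(\rho_j)\ge\min_{k\ge M/2}\Bigl(k-\frac{k+c_1M}{4c_1+2}\Bigr)=\frac M4=3N_0 .
\]
The map $\gamma\mapsto\Ad(U)^{-1}(\gamma^\phi-\rho_j)$ therefore preserves the set of $\gamma\in A\otimes xB_j$ with $\nu_{\lambda'}(\gamma)\ge2N_0$. On this set it multiplies the $z_j$-adic order of a difference by at least $3/2$. Its iterates converge to an element $\gamma_j'$ of the set with $L\gamma_j'=\rho_j$. Adding $\gamma_j'$ to $\gamma_j$ solves (\ref{eq-linear}) exactly. The new data are $cN$-bounded for $\lambda'$.\qed
\end{proof}

We apply Lemma~\ref{lem-step} $\lceil\log_2d\rceil$ times. Throughout, $N\le(pd)^{O(\log d)}$ and $\lambda\le(pd)^{O(\log d)}D$. The only infinite objects are the series $g_j$. A stage needs them modulo $z_j^{cN}$ to write down its linear system. To produce the new $g_j$ modulo $z_j^k$, it needs the old ones modulo $z_j^{k+cN}$ and $O(\log k)$ iterations. So it suffices to start with precision $(pd)^{O(\log d)}$. By boundedness, every coefficient kept has $x$-degree at most $(pd)^{O(\log d)}D$. The total time is $(pd)^{O(\log d)}(D\log\#\kappa)^{O(1)}$, which proves Theorem~\ref{thm-model}.\qed

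\end{document}
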